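\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\BGK}{\mathcal{BGK}}
\newcommand{\M}{\mathbf M}
\newcommand{\tM}{\widetilde{\mathbf M}}
\newcommand{\bL}{\mathbf L}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}
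\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Nonlinear instability of linearly stable BGK waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
We exhibit an open set of smooth Bernstein--Greene--Kruskal (BGK) waves of the one-dimensional Vlasov--Poisson system which are linearly stable and nonlinearly unstable. Perturbations of the same period, arbitrarily small in $L^\infty$, move to a fixed distance from every traveling wave. We also show that every strictly linearly stable wave is nonlinearly stable for a time $\delta^{-2/3}$ under well-prepared perturbations of size $\delta$ in a weighted $L^2$ space, with no smoothness or support condition at the separatrix. This time is optimal. The proofs combine a scale-invariant estimate for transport across the separatrix with a self-similar solution of a cubic amplitude equation.

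\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the nonlinear dynamics of the Vlasov--Poisson system
\begin{equation}\label{VP}
\pr_tf+\{f,v^2/2-\phi_f\}=0,\qquad \pr_x^2\phi_f=\int_\R f\,dv-1,\qquad \{f,g\}=\pr_xf\pr_vg-\pr_vf\pr_xg .
\end{equation}
Here $f\ge0$ describes electrons in a uniform ion background, $x\in\T=\R/2\pi\mathbb Z$ and $v\in\R$. It is classical that \eqref{VP} is globally well posed for bounded data that decay rapidly in $v$.

The inhomogeneous steady states of \eqref{VP} are the BGK waves \cite{BGK}. None of them is a decreasing function of the energy, so the energy--Casimir method does not apply. Bian, Grenier, Huang and Pausader \cite{BGHP} recently decided the \emph{linear} stability of generic small waves. This leaves the question of whether a linearly stable wave is stable. Our answer has three parts:
\begin{enumerate}
\item An open set of linearly stable waves is nonlinearly unstable.
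\item This happens next to every nondegenerate oscillatory threshold of waves that are constant near the trapped region, at any amplitude.
\item Linear stability does govern the nonlinear flow until the time at which this instability can occur.
\end{enumerate}

\subsection{BGK waves and their linear stability}

For a steady state $\mu$ with potential $\phi$, normalized by $\min\phi=0$, we write $\HH=v^2/2-\phi$ and $\DD h=\{h,\HH\}$. The separatrix $\{\HH=0\}$ divides the trapped region $\{\HH<0\}$ from the two free regions.

\begin{definition}
$\BGK$ is the set of nonnegative Schwartz steady states of \eqref{VP} with the following two properties. The potential has exactly two critical points, both nondegenerate. The period of the trapped orbits has a nonzero derivative with respect to the energy, including at the bottom of the well. We give $\BGK$ the Schwartz topology.
\end{definition}

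These conditions on $\phi$ are open, and they hold for small waves by comparison with the pendulum \cite[Appendix A]{BGHP}. For $\Re p>0$, the \emph{dielectric operator} acts on mean-zero potentials $\psi\in H^1(\T)$ by
\[
\M(p)\psi=\psi-\pr_x^{-2}\int_\R(p+\DD)^{-1}\{\mu,\psi\}\,dv .
\]
Its kernel consists of the modes that grow like $e^{pt}$. Galilean invariance forces a double zero at $p=0$, which we divide out. Set
\begin{gather}
(\psi,\chi)=\int_\T\pr_x\psi\,\pr_x\chi\,dx,\qquad \ell(\psi)=\frac{(\psi,\phi_x)}{(\phi_x,\phi_x)},\qquad \Pi\psi=\ell(\psi)\phi_x,\notag\\
\tM(p)=(1+\Pi/p)\,\M(p)\,(1+\Pi/p).\label{tM}
\end{gather}

\begin{definition}
A wave is \emph{strictly linearly stable} if $\tM(p)$ is invertible for $\Re p>0$ and $\sup_{\Re p>0}\|\tM(p)^{-1}\|_{H^1\to H^1}<\infty$.
\end{definition}

This is the strong Penrose condition for a BGK wave. It excludes growing modes and neutral modes of nonzero frequency, and it gives linear Landau damping (Remark \ref{RemLin}). The operator of \cite{BGHP} is $\pr_x\M(i\theta)\pr_x^{-1}$. For the stable small even waves, \cite[Section 6]{BGHP} shows that $\M(p)^{-1}=O(|p|^{-2})\Pi+O(1)$. These waves are therefore strictly linearly stable.

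\subsection{Main results}

Let $\mathcal W\subset L^1(\T\times\R)$ be the set of profiles of all traveling wave solutions of \eqref{VP}. All speeds are allowed, and homogeneous equilibria are included.

\begin{theorem}\label{Main}
There is a nonempty open set $\mathcal U\subset\BGK$ such that every $\mu\in\mathcal U$ has the following two properties.
\begin{enumerate}
\item[\bf(S)] {\bf Linear stability.} The wave $\mu$ is strictly linearly stable.
\item[\bf(I)] {\bf Nonlinear instability.} There is a continuous global solution $f\ge0$ of \eqref{VP}, which is not a traveling wave, such that
\begin{equation}\label{Ancient}
\|\langle v\rangle^n(f(t)-\mu)\|_{L^\infty}\le C_n|t|^{-1}\qquad\text{for all } t\le-1,\ n\ge0 .
\end{equation}
Consequently there are $\eps_0>0$, smooth solutions $f_j\ge0$ and times $t_j>0$ with
\[
\|\langle v\rangle^n(f_j(0)-\mu)\|_{L^\infty}\to0\ \text{ for every }n,\qquad \operatorname{dist}_{L^1}(f_j(t_j),\mathcal W)\ge\eps_0 .
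\]
\end{enumerate}
The set $\mathcal U$ contains waves of arbitrarily small amplitude which are everywhere positive and whose energy distribution has nonzero slope at the separatrix.
\end{theorem}

The second result says how long linear theory remains valid. Let $P_0$ be the average along the orbits of $\HH$, and let $P=1-P_0$. With $N_0$ a large absolute constant, define the weight
\[
\mathsf m_T=\Big(\operatorname{dist}\big(\HH,\{0,-\max\phi\}\big)+T^{-1}\Big)^{-1/5}+\langle v\rangle^{N_0}.
\]
It is bounded in $L^2_{loc}$ uniformly in $T$.

\begin{theorem}\label{Time}
Let $\mu\in\BGK$ be strictly linearly stable. There are $c,C,\delta_0>0$ with the following property. Let $\delta\le\delta_0$, and let $f(0)=\mu+h_0\ge0$ be bounded and rapidly decreasing, with $\iint h_0=0$ and
\begin{equation}\label{Data}
\|\mathsf m_{\delta^{-2/3}}h_0\|_{L^2}\le\delta,\qquad
\Big|\iint vh_0\Big|+\Big|\iint vP_0h_0\Big|+\Big\|\int P_0h_0\,dv\Big\|_{H^{-9/20}}\le\delta^{4/3}.
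\end{equation}
Then there is a center $x_0(t)$ such that $h(t,x,v)=f(t,x-x_0(t),v)-\mu(x,v)$ and its electric field $E_h$ satisfy
\[
\sup_{0\le t\le T}\|h(t)\|_{L^2}^2+\int_0^T\|E_h(t)\|_{L^\infty}^2\,dt\le C\delta^2,\qquad T=c\,\delta^{-2/3}.
\]
The exponent is optimal. If $\mu\in\mathcal U$, then for all small $\delta$ some solution obeying \eqref{Data} is at distance at least $\eps_0$ from $\mathcal W$ at a time $O(\delta^{-2/3})$.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item The second condition in \eqref{Data} holds for data of zero momentum that are well prepared in the sense of \cite{BGHP}, that is, $P_0h_0=0$. Arbitrary neutral data of size $\delta_1$ in weighted $L^\infty$ satisfy \eqref{Data} with $\delta\simeq\delta_1^{3/4}$. For them the theorem reaches the trapping time $\delta_1^{-1/2}$.
\item The solution in \eqref{Ancient} has the same energy, momentum and Casimirs as $\mu$. The instability cannot be removed by modulating within the family of BGK waves.
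\item We do not prove that every BGK wave is unstable. The stable small even waves of \cite{BGHP} obey Theorem \ref{Time} when they are Schwartz, and their stability for all time remains open. We also make no claim about perturbations that are small in $C^k$.
\end{enumerate}
\end{remark}

\subsection{Prior work}

\subsubsection{Stability of BGK waves}
The known nonlinear instability theorems start from a growing mode. It is inherited from an unstable homogeneous state in \cite{GS}, and it has twice the period of the wave in \cite{Lin}. Guo and Lin \cite{GuoLin} constructed the first spectrally stable waves, which are flat near the trapped region. Linear damping with a nonuniform background is proved in \cite{Des,HM,Wed}, and the theory of \cite{BGHP} is carried over to the Vlasov--HMF model in \cite{BGHP2}.

Long-time nonlinear stability with trapped particles was obtained by Chaturvedi and Luk \cite{CL} near vacuum in a Kepler potential, and by Faou, Rousset and Seetohul \cite{FRS} for the HMF model. The latter reach the time $1/\delta$ for symmetric $H^6$ perturbations supported away from the separatrix. Near homogeneous states, low regularity allows undamped waves \cite{LZ} and growth of Sobolev norms through echoes \cite{Bed,Luo}. These results do not give Lyapunov instability in $L^1$. To our knowledge, Theorem \ref{Main} is the first instability result for a linearly stable BGK wave.

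\subsubsection{Subcritical growth and critical layers}
That modes of negative energy may cause nonlinear instability is an old expectation, see \cite{MP}. Dupree \cite{Dup} predicted the growth of phase-space holes below the linear threshold in electron--ion plasmas. The cubic operator \eqref{N} below was derived formally by Hickernell \cite{Hic} for critical layers, and by Berk, Breizman and Pekker \cite{BBP} for plasmas. Self-similar solutions of their equation that blow up with exponent $5/2$ appear in \cite{GL,BBP}. We use a different balance, with exponent $2$, as $t\to-\infty$. Solving \eqref{VP} from infinite time goes back to \cite{CM}.

\section{Additional material and remarks}

\subsection{The boundary of the stable set}

We call a solution $\nu$ of $\DD\nu=0$ \emph{flat} if $\nu\in C_c^\infty$ and $\nu$ is constant near $\{\HH\le0\}$. Flat profiles are \emph{close} if they and their potentials are close in $C^\infty$, and their gradients are supported in a common compact subset of the free regions.

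In each region we use action-angle variables $(\varphi,I)$ with frequency $\omega(I)>0$. We write $\psi_n(I)$ for the $n$-th Fourier coefficient of $\psi$ in $\varphi$, and $\mu'=\pr_I\mu$. For flat waves, $\M$ and $\tM$ are smooth up to $\Re p=0$ (Lemma \ref{Reg}).

\begin{definition}\label{DefTh}
A flat wave $\mu_*\in\BGK$ is an \emph{oscillatory threshold} if there is $\Omega_*>0$ such that:
\begin{enumerate}
\item[(T1)] $\tM(p)$ is invertible for $\Re p\ge0$, except at $p_*=-i\Omega_*$ and at $\overline{p_*}$;
\item[(T2)] the kernels of $\M(p_*)$ and of its transpose for $(\cdot,\cdot)$ are spanned by $\psi^*$ and $\chi^*$, with $(\M'(p_*)\psi^*,\chi^*)=1$.
\end{enumerate}
It is \emph{nondegenerate} if the following finite sum over resonant free orbits is not zero:
\begin{equation}\label{b}
b_*=-4\pi^2i\sum_{n\omega(I)=\Omega_*}n^4\,\omega'\,\mu_*'\,\chi^*_{-n}\,\psi^*_n\,|\psi^*_n|^2 .
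\end{equation}
\end{definition}

\begin{theorem}\label{Threshold}
Let $\mu_*$ be a nondegenerate oscillatory threshold. Every strictly linearly stable flat wave close enough to $\mu_*$ has a neighborhood in $\BGK$ on which {\bf(S)} and {\bf(I)} hold.
\end{theorem}

No sign is imposed on $b_*$, and the waves in the neighborhood need not be flat. Theorem \ref{Main} follows from Theorem \ref{Threshold} and the next proposition, which is proved in Appendix \ref{App}.

\begin{proposition}\label{Example}
There are nondegenerate oscillatory thresholds of arbitrarily small amplitude which are limits of strictly linearly stable flat waves. Each of the latter is a limit in $\BGK$ of positive waves with nonzero slope at the separatrix.
\end{proposition}

\subsection{Main ideas of the proof}

\subsubsection{Competing resonances}
A mode of a homogeneous plasma resonates with a single velocity, where the slope vanishes at a threshold. A mode of a BGK wave resonates with several orbits. At a threshold, absorption on some orbits cancels emission on the others, and the nonlinearity upsets this cancellation. On the stable side, the amplitude of the mode formally obeys $\dot A+\lambda A=b_*\NN[A]$ with $\Re\lambda>0$, where
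\begin{equation}\label{N}
\NN[A](t)=\int_0^\infty\!\!\int_0^\infty\tau^2A(t-\tau)A(t-\tau-\sigma)\overline{A(t-2\tau-\sigma)}\,d\sigma\,d\tau .
\end{equation}
Take $A=g|t|^{-\alpha}$ with $\Re\alpha=2$. Then $\NN[A]$ is a multiple of $g^2A$, while $\dot A$ is negligible as $t\to-\infty$. This gives an approximate solution with $g^2\simeq|\lambda|$.

\subsubsection{Critical errors}
Higher harmonics and the separatrix layer scale in time exactly as $A$ does. Their relative size is small, but it does not decay. We therefore need the self-similar solution to be normally hyperbolic. We prove this by letting the exponent $\alpha$ vary in a complex strip.

\subsubsection{The separatrix}
Particles may cross the separatrix at all times, so we never differentiate the full solution. We test it against solutions of a damped transport equation, as in the proof of averaging lemmas \cite{DL}. The damping is adapted to the frequency and to the distance from the separatrix. The test functions are controlled by a smoothing estimate of Kato's type \cite{Kato}.

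\section{Notations and basic results}

\subsection{Conventions}

We write $\langle f,g\rangle=\iint fg\,dx\,dv$. In action-angle variables, $dx\,dv=d\varphi\,dI$ and $\DD=\omega\pr_\varphi$, and $\omega'>0$ in the free regions. The operator $\pr_x^{-2}$ discards the mean. We fix $s=38/25$ and $s'=31/20$, so that $3/2<s<s'<25/16$.

Time ranges over $(-\infty,-T_0]$ with $T_0\ge1$. Implicit constants do not depend on $T_0$ and are locally uniform in $\phi$. We set
\begin{gather*}
\|\psi\|_{X^\sigma}=\sup_{T\ge T_0}T^{3/2}\|\psi\|_{L^2(-\infty,-T;H^\sigma)},\qquad \|r\|_Y=\sup_t|t|^{3/2}\|\mathsf m_{|t|}r(t)\|_{L^2},\\
\|S\|_Z=\sup_{T\ge T_0}T^{3/2}\int_{-\infty}^{-T}\|\mathsf m_{|t|}S(t)\|_{L^2}\,dt,
\end{gather*}
and we write $X$ for the scalar version of $X^\sigma$. A dyadic decomposition gives
\begin{equation}\label{Dyadic}
\int_{-\infty}^{-T}|t|^{\sigma}|A|\,dt\les T^{\sigma-1}\|A\|_X\ \ (\sigma<1),\qquad
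\big\||t|^\sigma A\big\|_{L^2(-\infty,-T)}\les T^{\sigma-\frac32}\|A\|_X\ \ (\sigma<\tfrac32).
\end{equation}
A bounded holomorphic function on $\{\Re p>0\}$ defines a causal multiplier on $L^2_t$. It is therefore bounded on $X^\sigma$.

\subsection{The moving frame}

Let $V_\psi=\psi-\ell(\psi)v$ and $W_\chi=\chi+\ell(\chi)v$. Define
\[
\OO h=\pr_x^{-2}\int h\,dv-\frac{\langle h,v\rangle}{(\phi_x,\phi_x)}\phi_x,\qquad \bL_\nu(p)\psi=\OO(p+\DD)^{-1}\{\nu,V_\psi\},
\]
so that $(\OO h,\chi)=-\langle h,W_\chi\rangle$. Suppose that $\mu+h=f(t,x-x_0,v)$ and $\dot x_0=\ell(\psi)$. Then \eqref{VP} is equivalent to $\psi=\pr_x^{-2}\int h\,dv$ together with
\begin{equation}\label{Mod}
\pr_th+\{h,\HH-V_\psi\}=\{\mu,V_\psi\}.
\end{equation}

\begin{lemma}\label{Frame}
(i) We have $\tM=1-\bL_\mu$.

(ii) Let $\psi\in X^s$, and let $h$ solve \eqref{Mod} with $h(-\infty)=0$. If $\psi=\OO h$, then $\langle h,v\rangle\equiv0$, so that $f$ solves \eqref{VP}.
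\end{lemma}

\begin{proof}
(i) Differentiating $\DD\mu=0$ in $x$ gives $(p+\DD)\pr_x\mu=\{\mu,pv+\phi_x\}$. Let $h=(p+\DD)^{-1}\{\mu,V_\psi\}$ and $R=\psi-\pr_x^{-2}\int h\,dv$. The identity shows that $R=\M(1+\Pi/p)\psi$. Testing the equation for $h$ against $v$ gives
\[
p\langle h,v\rangle=\langle h,\phi_x\rangle+\int\psi_x\phi_{xx}\,dx=(R,\phi_x).
\]
Hence $\psi-\OO h=(1+\Pi/p)R$.

(ii) Let $J_0=\langle h,v\rangle$. The density of $\mu+h$ is $1+(\phi+\psi)_{xx}+J_0\phi_{xxx}/(\phi_x,\phi_x)$. Integrating it against $(\phi+\psi)_x$ gives $\dot J_0=-(1+O(\|\psi\|_{H^1}))J_0$. Since $\psi\in L^1_tH^1$ and $J_0(-\infty)=0$, we get $J_0\equiv0$.
\end{proof}

\subsection{Dyadic layers}

Fix a dyadic partition of unity $1=\sum\zeta$ by functions that are constant on orbits. Each $\zeta$ is supported in an annulus $\cA$, with a dyadic parameter $\eta\le1$, of one of three types:
\[
\text{(h)}\ \ |\HH|\simeq\eta,\qquad\quad \text{(e)}\ \ \HH+\max\phi\simeq\eta,\qquad\quad(\infty)\ \ \HH\simeq\eta^{-1}.
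\]
On the first two types we use $J=\HH/\eta$, $\pr=(\pr_\varphi,\pr_J)$ and $\varrho=|\nabla\HH|\gtrsim\eta^{1/2}$. We set $\kappa^2=\eta$ on type (h) and $\kappa=1$ on type (e), and $\varpi=\eta/\kappa^2$. The symbols $\lea$ and $\approx$ allow a fixed power of $\log(2/\eta)$.

\begin{lemma}\label{Layers}
On a layer of type (h) or (e):
\begin{enumerate}
\item[(i)] $\omega\approx1$, $\max\omega\les\min\omega$, $|\pr_J\omega|\approx\varpi$ and $|\pr_J^2\omega|\lea\varpi$;
\item[(ii)] $|\pr x|+|\pr v|\lea\varrho$, and $|\nabla q|\lea\eta^{-1}|\pr q|$ for any function $q$;
\item[(iii)] for $\chi=\chi(x)$,
\[
\sup_J\big(\eta^{1/6}\|\chi\|_{L^1_\varphi}+\|\varrho\chi\|_{L^1_\varphi}\big)\les\|\chi\|_{L^3(\T)},\qquad \|\varrho^{1/2}\chi\|_{L^2(\cA)}\les\eta^{1/2}\|\chi\|_{L^2(\T)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Near the separatrix the period has the classical form $-c_1(\HH)\log|\HH|+c_2(\HH)$, with $c_1,c_2$ smooth and $c_1(0)>0$. Elsewhere it is smooth, with nonzero derivative.

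(ii) Let $X_\HH$ be the Hamiltonian vector field, so that $\pr_\varphi(x,v)=X_\HH/\omega$. Measure $\varphi$ from the maximum of $\phi$. The derivative in $\HH$ of the base point is then $\mathbf n=\nabla\HH/\varrho^2$. The bracket $[X_\HH,\mathbf n]$ is tangent to the orbits and is $O(1/\varrho)$. So within one period the flow maps $\mathbf n$ to $\mathbf n+cX_\HH$, where $|c|\les\oint\varrho^{-2}dt\lea1/\eta$. The derivative of the period is $O(1/\eta)$. Hence $|\pr_J(x,v)|\lea\eta/\varrho+\varrho\les\varrho$. The second bound follows because the Jacobian is $\eta/\omega$.

(iii) On an orbit $d\varphi=\omega\,dx/|v|$. Since the critical points of $\phi$ are nondegenerate, $\|1/v\|_{L^{3/2}(dx)}\les\eta^{-1/6}$ and $\|\varrho/v\|_{L^{3/2}(dx)}\les1$. On a vertical section of $\cA$, either $\varrho\simeq|v|$ and the length is $O(\eta/|v|)$, or $\varrho$ and the length are both $O(\eta^{1/2})$. In both cases $\int\varrho\,dv\les\eta$.
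\end{proof}

\section{Transport across the separatrix}

A Schwartz solution $\nu$ of $\DD\nu=0$ is a smooth function $F(\HH)$ on the closure of each region. We write $[\nu]$ for a fixed Schwartz seminorm of high order.

\begin{proposition}\label{Transport}
Let $\psi\in L^1_{loc}W^{2,\infty}$ be real with $\|\psi\|_{X^s}\le1$. Let $r$ solve
\begin{equation}\label{req}
\pr_tr+\{r,\HH-V_\psi\}=\{\nu,V_{\tilde\psi}\}+S,\qquad r(-\infty)=0,
\end{equation}
and let $r^0$ solve the same equation with $\psi=0$. Put $G=[\nu]\|\tilde\psi\|_{X^s}+\|S\|_Z$. Then, for some absolute $\theta>0$,
\begin{gather}
\|r\|_Y+\|\OO Pr^0\|_{X^{s'}}+\sup_t\,t^2\|\OO P_0(r-r^0)(t)\|_{H^{s'}}\les G,\label{T1}\\
\|\OO(r-r^0)\|_{X^{s'}}\les\|\psi\|_{X^s}^\theta G,\qquad\quad \sup_{\Re p>0}\|\bL_\nu(p)\|_{H^1\to H^{s'}}\les[\nu].\label{T2}
\end{gather}
The source $S$ may be a Dirac mass in time.
\end{proposition}

\begin{proof}
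We may assume that $[\nu]=1$ and that the sources are real. By truncation we may also assume that they vanish near $t=-\infty$. We write the estimates on layers of type (h) and (e). On type $(\infty)$ they hold with the loss of a fixed power of $\eta$. This loss is absorbed by the decay of $\nu$ and by $\langle v\rangle^{N_0}$.

\medskip\noindent\emph{Step 1: test functions.}
Let $a(x,v)$ be supported in $\cA$ and let $k\ge1$. We say that $a$ has \emph{size} $N$ if, for all trigonometric polynomials $\chi(x)$ of degree at most $2k$,
\[
\sup_J\|a\chi\|_{L^1_\varphi}+k^{-1}\sup_J\|\pr(a\chi)\|_{L^1_\varphi}+\eta^{-1/2}\|a\chi\|_{L^2}\le N\|\chi\|_{L^2}.
\]
Lemma \ref{Layers} and Bernstein's inequality give
\begin{equation}\label{Sizes}
N\lea k^{\frac16}\eta^{-\frac16}\ \text{ for }a=\zeta,\ \zeta v;\qquad\quad
N\lea\begin{cases}k^{\frac16}&\text{(h)}\\ k^{\frac16}\eta^{\frac13}&\text{(e)}\end{cases}\ \text{ for }a=\zeta\nabla\nu .
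\end{equation}
In the last case we used that $\nabla\nu=F'\nabla\HH$, so that $|a|+|\pr a|\lea\varrho$.

Let $w=a\chi(t,x)$. By Parseval's identity in $\varphi$,
\[
\Big\|\int e^{t\DD}Pw(t)\,dt\Big\|_{L^2}^2=2\pi\sum_{n\ne0}\int|\widehat w_n(-n\omega(I),I)|^2\,dI,
\]
where the hat is the Fourier transform in $t$. We change variables to $\tau=-n\omega$ and use $|\pr_I\omega|\approx\kappa^{-2}$. For fixed $\tau$, the sum of $1/|n|$ over the admissible $n$ is bounded, by Lemma \ref{Layers}(i). Also $|\widehat w_n(\tau,I)|\le N\|\widehat\chi(\tau)\|_{L^2}$. Hence
\begin{equation}\label{Kato}
\Big\|\int e^{t\DD}Pw(t)\,dt\Big\|_{L^2}\lea\kappa N\|\chi\|_{L^2_{t,x}} .
\end{equation}
The same holds for $\pr w$, with $kN$ in place of $N$.

Next, for time-independent $\chi$ and $\tilde V=V_{\tilde\psi}$,
\[
\big\langle(p+\DD)^{-1}\{\nu,\tilde V\},w\big\rangle=-2\pi\sum_{n\neq0}\int\frac{F'\,\tilde V_nw_{-n}}{\omega-ip/n}\,\eta\,dJ .
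\]
The Cauchy transform of a compactly supported H\"older function is bounded. So the $n$-th term is $\lea\kappa^2\|\tilde V_n\|_{C^{1/12}}\|w_{-n}\|_{C^{1/12}}$, with norms taken in $J$. Put $D=(\max_\cA\varrho)^{1/2}\|\tilde\psi\|_{H^1}$. Then
\[
|\tilde V_n|\les D/|n|,\qquad [\tilde V_n]_{C^{1/2}}\lea D,\qquad |w_n|\le N\min(1,k/|n|),\qquad |\pr_Jw_n|\le kN .
\]
Interpolating and summing in $n$, we find
\begin{equation}\label{LAP}
\big|\big\langle(p+\DD)^{-1}\{\nu,\tilde V\},w\big\rangle\big|\lea\kappa_1k^{1/4}N\|\tilde\psi\|_{H^1}\|\chi\|_{L^2},\qquad
\kappa_1=\begin{cases}\eta&\text{(h)}\\\eta^{1/4}&\text{(e).}\end{cases}
\end{equation}
Take $a=\zeta$ and $a=\zeta v$, and sum over the layers and over dyadic $k$. This gives the bound on $\bL_\nu$.

\medskip\noindent\emph{Step 2: a damped dual problem.}
Let $\chi$ be supported in $-2T\le t\le-T$, with $\|\chi\|_{L^2_{t,x}}=1$. Put
\[
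R_\cA=\sup_{t\le-T}|t|^{3/2}\|r(t)\|_{L^2(\cA)}+T^{3/2}\int_{-\infty}^{-T}\|S\|_{L^2(\cA)}\,dt .
\]
We claim that
\begin{equation}\label{Robust}
T^{3/2}\Big|\int\langle r,Pw\rangle\,dt\Big|\lea k^{1/4}N\big(\kappa^{1/2}R_\cA+\kappa_1\|\tilde\psi\|_{X^s}\big).
\end{equation}
Let $\gamma=k^{1/2}/(\kappa T)$. If $\gamma\ge\varpi$, then $(T\eta)^{1/2}\le\kappa^{1/2}k^{1/4}$, and the Cauchy--Schwarz inequality suffices. Otherwise, set $q(t)=\int_0^\infty e^{-\gamma\tau}e^{\tau\DD}Pw(t+\tau)\,d\tau$. Testing \eqref{req} against $q$ gives
\begin{equation}\label{Dual}
\int\langle r,Pw\rangle\,dt=\int\Big(\langle\{\nu,\tilde V\},q\rangle+\langle S,q\rangle+\gamma\langle r,q\rangle-\langle r,\{q,V_\psi\}\rangle\Big)dt .
\end{equation}
We have $\pr_Je^{\tau\DD}=e^{\tau\DD}(\pr_J+\tau\pr_J\omega\,\pr_\varphi)$. So \eqref{Kato} and Lemma \ref{Layers}(ii) give
\[
\|q\|_{L^\infty_tL^2}\lea\kappa N,\qquad\|q\|_{L^2_tL^2}\lea\kappa N\gamma^{-1/2},\qquad\|\nabla q\|_{L^2_tL^2}\lea\kappa^{-1}kN\gamma^{-3/2}.
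\]
The first term of \eqref{Dual} is bounded by \eqref{LAP} and Plancherel's theorem. After multiplication by $T^{3/2}$, the other three are
\[
\lea NR_\cA\big(\kappa+\kappa(\gamma T)^{1/2}+\kappa^{-1}k(\gamma T)^{-3/2}\big)\les NR_\cA\,\kappa^{1/2}k^{1/4}.
\]
This proves \eqref{Robust}. The proof is unchanged if the source $\{\nu,\tilde V\}$ is multiplied by $\zeta$.

\medskip\noindent\emph{Step 3: the bound in $Y$.}
By \eqref{Dyadic}, $\int_{-\infty}^t\|\nabla V_\psi\|_{L^\infty}\les1/|t|$. Hence $\mathsf m_{|t|}$ varies by a bounded factor along characteristics before time $t$. Since $\mathsf m_T$ increases with $T$, the part of $r$ generated by $S$ is $O(\|S\|_Z)$ in $Y$.

The rest is $\sum r_\zeta$, where $r_\zeta$ is generated by $\zeta\{\nu,\tilde V\}$. This source has zero orbit averages, and
\[
\tfrac12\|r_\zeta(t)\|_{L^2}^2=-\int_{-\infty}^t\big\langle r_\zeta,\,P\big(\zeta\pr_v\nu\,\pr_x\tilde\psi+\zeta\pr_x\nu\,\ell(\tilde\psi)\big)\big\rangle\,dt' .
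\]
We decompose dyadically in time and in the frequency of $\pr_x\tilde\psi$, and apply \eqref{Robust} and \eqref{Sizes}. The sum in $k$ converges because $5/12<s-1$. With $R_\zeta=\sup_t|t|^{3/2}\|r_\zeta(t)\|_{L^2}$, we obtain
\[
R_\zeta^2\lea\eta^{1/4}\|\tilde\psi\|_{X^s}R_\zeta+\eta^{1/2}\|\tilde\psi\|_{X^s}^2,\qquad\text{hence}\qquad R_\zeta\lea\eta^{1/4}\|\tilde\psi\|_{X^s}.
\]
On the support of $r_\zeta(t)$ we have $\mathsf m_{|t|}\les\eta^{-1/5}$. Summing over the layers gives $\|r\|_Y\les G$. The same holds for $r^0$.

\medskip\noindent\emph{Step 4: the field.}
Take $w=\zeta\chi$ with $\chi$ normalized and at frequencies $\simeq k$, or $w=\zeta v\chi$ with $\chi$ independent of $x$ and $k=1$. Let $|t|\simeq T$.

Suppose first that $\eta\le1/T$. By Step 3 and \eqref{Sizes}, the pairings of $r(t)$ and $r^0(t)$ with $Pw$ and $P_0w$ are
\[
\lea GT^{-3/2}T^{-1/5}\eta^{1/3}k^{1/6}\le GT^{-2}\eta^{1/30}k^{1/6}.
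\]

Suppose now that $\eta\ge1/T$. Then $R_\cA\les\eta^{1/5}G$, so the right side of \eqref{Robust} is $\lea G\eta^{1/30}k^{5/12}$, both for $r$ and for $r^0$. It remains to treat $P_0w$ for fixed $\chi$. Lemma \ref{Layers} gives
\[
\|P_0w\|_{L^2}\les\eta^{1/4},\qquad\|\nabla P_0w\|_{L^2}\lea\eta^{-1}\|\pr_Jw\|_{L^2}\lea\eta^{-1/2}k .
\]
We also have $\|P_0w\|_{L^2}\les k^{-1/4}$. To see this, let $c(v)$ be a smooth cutoff to $|v|\ge k^{-1/2}$, and write
\[
\chi=\DD\big(v^{-1}c\,\pr_x^{-1}\chi\big)-\phi_x\,\pr_v(v^{-1}c)\,\pr_x^{-1}\chi+(1-c)\chi .
\]
The first term has zero orbit averages, and the other two are $O(k^{-1/4})$ in $L^2$. Since $\pr_t\langle r-r^0,P_0w\rangle=-\langle r,\{P_0w,V_\psi\}\rangle$, we get
\[
|\langle(r-r^0)(t),P_0w\rangle|\lea G\eta^{\frac15}T^{-\frac32}\min\big(\eta^{\frac18}k^{-\frac18},\,T^{-1}\eta^{-\frac12}k\|\psi\|_{X^s}\big)\le GT^{-2}\eta^{\frac1{80}}k^{\frac7{16}}\|\psi\|_{X^s}^{\frac12}.
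\]
Since $2-s'>7/16$, all these bounds can be summed, and \eqref{T1} follows.

Finally, we use \eqref{Dual} with $\gamma=0$, for which $\|\nabla q(t)\|_{L^2}\les(k/\eta)^C|t|$. Together with \eqref{Dyadic} this gives
\[
T^{3/2}\Big|\int\langle r-r^0,Pw\rangle\,dt\Big|\les(k/\eta)^C\|\psi\|_{X^s}G .
\]
A weighted geometric mean of this bound and the previous ones proves \eqref{T2}.
\end{proof}

\begin{remark}\label{RemLin}
By \eqref{T2} and the identity $\tM^{-1}=1+\bL_\mu\tM^{-1}$, strict linear stability bounds $\tM^{-1}$ on $H^s$. For well-prepared data of zero momentum, the linearized potential in the moving frame is $\tM^{-1}\OO e^{-t\DD}h_0$. By \eqref{Kato} it lies in $L^2(0,\infty;H^s)$ whenever $\mathsf m_\infty h_0\in L^2$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{Time}, except for optimality]
Shift time so that the datum is given at $-2T$, and take $T_0=T$. Define $x_0$ by $\dot x_0=\ell(\psi)$ and $x_0(-2T)=0$, and extend $h$ and $\psi$ by zero. Then $h$ solves \eqref{req} with $\nu=\mu$, $\tilde\psi=\psi$ and $S=h_0\delta_{t=-2T}$, where $\|S\|_Z\les c^{3/2}$. Momentum is conserved. So for $t\ge-2T$,
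\[
\tM\psi=\OO Pe^{-(t+2T)\DD}h_0+\Big[\OO P_0h_0+\frac{\langle h_0,v\rangle}{(\phi_x,\phi_x)}\phi_x\Big]+\OO(h-h^0).
\]
The bracket has norm $\les T^2\delta^{4/3}=c^2$ in $X^s$. As long as $\|\psi\|_{X^s}\le1$, Proposition \ref{Transport} gives
\[
\|\psi\|_{X^s}\les c^{3/2}+\|\psi\|_{X^s}^{1+\theta}.
\]
For small $c$, continuity in the final time yields $\|\psi\|_{X^s}+\|h\|_Y\les c^{3/2}=T^{3/2}\delta$.
\end{proof}

\section{Study of the dielectric operator near a threshold}

In this section and the next, $\nu$ is flat. We do not assume that its density generates $\phi$.

\begin{lemma}\label{Reg}
For $j\ge1$, the operator $\bL_\nu(p)$ and its transpose are smooth functions of $p\in\{\Re p\ge0\}$ with values in $\mathcal L(H^j,H^{j+2})$. In $\mathcal L(H^j)$ they are $O(1/|p|)$. Together with their derivatives in $p$, they depend on $(\nu,\phi)$ in a $C^1$ way in $\mathcal L(H^j)$. The same holds for $1-\M$.
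\end{lemma}

\begin{proof}
Let $\mathbf K(t)\psi=\OO e^{-t\DD}P(F'V_\psi)$. Since $\{\nu,V\}=-\DD(F'V)$, the operator $\bL_\nu$ is the Laplace transform of $\pr_t\mathbf K$. For bounded $t$ the flow preserves $H^j$, so $\mathbf K(t)$ maps $H^j$ to $H^{j+2}$. Each derivative in $t$ or in a parameter costs at most one derivative in $x$.

On free orbits $x\mapsto\varphi(x,I)$ is a diffeomorphism. Hence $\psi\mapsto\int e^{-t\DD}P(F'\psi)\,dv$ has the kernel
\[
\sum_{n\ne0}\int c(x,y,I)\,e^{in(\varphi(x,I)-\varphi(y,I)-\omega(I)t)}\,dI,\qquad c\in C_c^\infty .
\]
For large $t$, the derivative of the phase in $I$ has size $\simeq|n|t$. So this kernel and all its derivatives decay faster than any power of $t$. The terms containing $v$ are treated in the same way. The lemma follows by integrating by parts once in $t$, in either direction.
\end{proof}

\begin{lemma}\label{Pole}
Let $\nu$ be close to an oscillatory threshold $\mu_*$. There is a real number $\gamma_0$, continuous in $(\nu,\phi)$ and zero at the threshold, such that $1-\bL_\nu$ is invertible on $\{\Re p\ge0\}$ if and only if $\gamma_0>0$. In that case
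\begin{equation}\label{PoleDec}
(1-\bL_\nu(p))^{-1}=\frac{u\,(\cdot,w)}{p-p_0}+\frac{\overline u\,(\cdot,\overline w)}{p-\overline{p_0}}+\mathbf R(p),\qquad\Re p_0=-\gamma_0,
\end{equation}
where $\mathbf R$ is holomorphic and uniformly bounded on $H^1$ and on $H^s$. As $\nu\to\mu_*$, we have $p_0\to p_*$. Moreover $u$ and $w$ converge in $C^\infty$ to $u_*=(1+\Pi/p_*)^{-1}\psi^*$ and $w_*=(1+\Pi/p_*)^{-1}\chi^*$.
\end{lemma}

\begin{proof}
By Lemma \ref{Reg} and conjugation, it suffices to work near $p_*$. Choose smooth $e,e'$ with $(e,w_*)=(u_*,e')=1$. The following bordered operator is invertible, and we write
\[
\begin{pmatrix}1-\bL_\nu(p)&e\\(\cdot,e')&0\end{pmatrix}^{-1}=\begin{pmatrix}\mathbf E(p)&u(p)\\(\cdot,w(p))&-\mathfrak d(p)\end{pmatrix}.
\]
Then $1-\bL_\nu$ is invertible exactly when $\mathfrak d\ne0$, and its inverse is $\mathbf E+\mathfrak d^{-1}u\,(\cdot,w)$. At the threshold, (T2) and \eqref{tM} give $\mathfrak d(p_*)=0$ and $\mathfrak d'(p_*)=1$.

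By the implicit function theorem there is a unique $p_1\in i\R$ near $p_*$ for which $\gamma_0:=\mathfrak d(p_1)/\mathfrak d'(p_1)$ is real. Thus
\[
\mathfrak d(p)=\mathfrak d'(p_1)\big(\gamma_0+p-p_1+O(|p-p_1|^2)\big).
\]
If $\gamma_0=0$, then $p_1$ is a zero. If $\gamma_0<0$, Rouch\'e's theorem gives a zero with $\Re p>0$. If $\gamma_0>0$, then $|\mathfrak d|\simeq\gamma_0+|p-p_1|$. In that case \eqref{PoleDec} holds with $p_0=p_1-\gamma_0$, $u=u(p_1)$ and $w=w(p_1)/\mathfrak d'(p_1)$. The smoothness of $u$ and $w$ follows from Lemma \ref{Reg}.
\end{proof}

\section{The cubic response}

\begin{proposition}\label{Cubic}
Let $u$ be smooth, let $\Omega$ be close to $\Omega_*$, let $g,\rho$ be small, and let $T_0\ge g^{-10}$. Let $\psi\in L^1_{loc}W^{2,\infty}$ have the form
\[
\psi=2\Re\big(Ae^{-i\Omega t}u\big)+\psi^\sharp,\qquad\|A\|_X\les g,\quad\|\dot A\|_X\les g^3,\quad\|\psi^\sharp\|_{X^s}\le\rho^2g^2 .
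\]
Let $h$ solve \eqref{Mod} with $\nu$ in place of $\mu$ and $h(-\infty)=0$. Put $\cS_\nu=\OO h-\bL_\nu\psi$. Then $\|\cS_\nu\|_{X^s}\les g^{2+\theta}$ for some absolute $\theta>0$. Moreover, for smooth $w$,
\begin{equation}\label{CubicEst}
\Big\|(\cS_\nu,w)-b\,e^{-i\Omega t}\NN[A]-b'e^{i\Omega t}\overline{\NN[A]}\Big\|_X\les(\rho^2+g^{1/2})\,g^3 .
\end{equation}
Here $b'=O(1)$ and, with $U=V_u$ and $W=W_w$,
\begin{equation}\label{b2}
b=-4\pi^2i\sum_{n\omega(I)=\Omega}n^4\,\omega'\,\nu'\,W_{-n}U_n|U_n|^2 .
\end{equation}
The constants depend on finitely many derivatives of $u$ and $w$.
\end{proposition}

\begin{proof}
All distribution functions below are supported in a fixed compact union of free orbits, where $\mathsf m_T\simeq1$. Write $V_\psi=V=V_1+V^\sharp$ according to the decomposition of $\psi$. Define $h_1$ and $h_2$, vanishing at $-\infty$, by
\[
(\pr_t+\DD)h_1=\{\nu,V_1\},\qquad(\pr_t+\DD)h_2=\{h_1,V_1\}.
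\]

\noindent\emph{Step 1: expansion of $h$.}
By \eqref{Kato} and \eqref{Dyadic}, $\|\nabla h_1\|_{L^2}+\|\pr_\varphi\nabla h_1\|_{L^2}\les g|t|^{-1/2}$. The second derivative of $h_1$ in $I$ need not lie in $L^2$, so we truncate. Let
\[
\tilde h_1(t)=\int_{t/g}^te^{-(t-t')\DD}\{\nu,V_1(t')\}\,dt',\qquad(\pr_t+\DD)\tilde h_2=\{\tilde h_1,V_1\}.
\]
Then $\tilde h_1$ obeys the same bounds as $h_1$, and in addition
\[
\|\nabla(h_1-\tilde h_1)\|_{L^2}\les g^{3/2}|t|^{-1/2},\qquad\|\nabla^2\tilde h_1\|_{L^2}\les g^{1/2}|t|^{1/2}.
\]
Duhamel's formula and \eqref{Dyadic} give $\|h_2-\tilde h_2\|_Y\les g^{5/2}$ and
\[
\|\nabla\tilde h_2(t)\|_{L^2}\les\int_{-\infty}^t\Big(\|\nabla\{\tilde h_1,V_1\}\|_{L^2}+|t'|\,\|\pr_\varphi\{\tilde h_1,V_1\}\|_{L^2}\Big)dt'\les g^{3/2}|t|^{-1/2}.
\]
The function $h-h_1-\tilde h_2$ solves \eqref{req} with $\tilde\psi=\psi^\sharp$ and
\[
S=\{h_1,V^\sharp\}+\{h_1-\tilde h_1,V_1\}+\{\tilde h_2,V\},\qquad\|S\|_Z\les g^{5/2}.
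\]
Proposition \ref{Transport} therefore gives
\begin{equation}\label{Exp}
\|h\|_Y\les g,\qquad\|h-h_1-h_2\|_Y\les\rho^2g^2+g^{5/2}.
\end{equation}

\noindent\emph{Step 2: reduction to two multilinear terms.}
Let
\[
\BB[r,V](t)=-\int_{-\infty}^t\big\langle r(t_1),\{e^{(t-t_1)\DD}PW,V(t_1)\}\big\rangle\,dt_1 .
\]
As at the end of the proof of Proposition \ref{Transport}, $\|\BB[r,V_\psi]\|_X\les\|r\|_Y\|\psi\|_{X^s}$. The contribution of $P_0W$ to $(\cS_\nu,w)$ is $O(g^2|t|^{-5/2})$. By Duhamel's formula and \eqref{Exp},
\begin{equation}\label{Red}
-(\cS_\nu,w)=\BB[h_1,V_1]+\BB[h_2,V_1]+O_X\big((\rho^2+g^{1/2})g^3\big).
\end{equation}

\noindent\emph{Step 3: the cubic term.}
For $t>t_1>t_2>t_3$, put $\tau_1=t-t_1$, $\tau_2=t_1-t_2$ and $\tau_3=t_2-t_3$. Then $\BB[h_2,V_1](t)$ is the integral over $(t_1,t_2,t_3)$ of
\[
-\Big\langle e^{-\tau_2\DD}\big\{e^{-\tau_3\DD}\{\nu,V_1(t_3)\},V_1(t_2)\big\},\ \big\{e^{\tau_1\DD}PW,V_1(t_1)\big\}\Big\rangle .
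\]
In the factor $V_1(t_j)$, select a sign $\sigma_j$, with $A^+=A$ and $A^-=\overline A$, and an angular harmonic $n_j$. Put $k_j=\sum_{l\ge j}n_l$. Only $k_1\ne0$ and $k_3\ne0$ contribute. After integration in $(\varphi,I)$, we obtain a sum of terms
\begin{equation}\label{Term}
\int K(k\cdot\tau)\,\tau_1^{\epsilon_1}\tau_3^{\epsilon_3}\prod_{j=1}^3A^{\sigma_j}(t_j)e^{-i\sigma_j\Omega t_j}\,dt_j,\qquad\epsilon_1,\epsilon_3\in\{0,1\}.
\end{equation}
Here $K(z)=\int c(I)e^{-i\omega(I)z}dI$ with $c\in C_c^\infty$. Thus $K$ is Schwartz, and its seminorms decay rapidly in $(n_1,n_2,n_3)$.

For fixed $t_1$ and $t_2$, apply Young's inequality in $(t,t_3)$. Since $\tau_1\le|t_1|$ and $\tau_3\le|t_3|$, the norm of \eqref{Term} in $L^2(-\infty,-T)$ is at most a constant times
\begin{equation}\label{Tri}
\int_{t_2<t_1<-T}|t_1A(t_1)|\,|A(t_2)|\,\big\|t_3A\big\|_{L^2(-\infty,t_2)}\,dt_2\,dt_1\les T^{-3/2}\|A\|_X^3,
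\end{equation}
by \eqref{Dyadic}. The same computation shows that $\NN$ is a bounded trilinear operator on $X$. This remains true with absolute values and an extra factor $|t_3/t|^{1/4}$ in the integrand.

If $\epsilon_1\epsilon_3=0$, we gain a factor $1/T_0$. Assume from now on that $\epsilon_1=\epsilon_3=1$.

Suppose that $(n_j)$ is not parallel to $(\sigma_j)$. We have $k\cdot\tau=k_1t-\sum n_jt_j$. So there is an integer direction in $(t_1,t_2,t_3)$, of length $O(\max|n_j|)$, along which $k\cdot\tau$ is constant and $\sum\sigma_jt_j$ is not. We integrate by parts once in that direction. A derivative on $A$ gains $g^2$, and a derivative on $\tau_1\tau_3$ gains $1/T_0$. The only boundary term lies on $t_1=t_2$. Its norm is $\les g\int_{t_1<-T}|t_1|^{1/2}|A|^2dt_1\les g^3T^{-5/2}$. These terms are therefore $O(g^5)$ in $X$.

Suppose now that $n_j=n\sigma_j$. Unless $\sigma=\pm(1,1,-1)$, no two of the $k_j$ have opposite signs. Then $\tau_1\tau_3\le|k\cdot\tau|^2$ is absorbed by $K$, and we gain $1/T_0$.

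It remains to treat $\sigma=(1,1,-1)$, for which $k=(n,0,-n)$. The factor $\tau_1\tau_3$ arises when both derivatives $\pr_I$ fall on the exponentials, which gives
\[
c=2\pi i\,n^5\,\omega'^2\,\nu'\,W_{-n}U_n|U_n|^2 .
\]
After we factor out $e^{-i\Omega t}$, the integral in $\tau_3$ is $(K_1*B)(\tau_1)$, where
\[
K_1(\tau)=K(n\tau)e^{i\Omega\tau},\qquad B(\tau)=\tau_+\overline{A(t_2-\tau)}.
\]
Now $\|K_1*B-(\int K_1)B\|_{L^2}\les\|B'\|_{L^2}\les g^3|t_2|^{-1/2}$. Up to $O(g^5)$, the term is thus $(\int K_1)e^{-i\Omega t}\NN[A]$. By Fourier inversion, $\int K_1$ is the sum of $2\pi c/(n\omega')$ over the orbits with $n\omega=\Omega$. In view of the sign in \eqref{Red}, this gives \eqref{b2}. The opposite choice of $\sigma$ gives $b'$.

\medskip\noindent\emph{Step 4: the quadratic term.}
The term $\BB[h_1,V_1]$ has the same form, with two factors, a weight $\tau_1^{\epsilon_1}$, and $k_1k_2\ne0$. Young's inequality in $(t,t_2)$ bounds it by $g^2$, with a gain $1/T_0$ if $\epsilon_1=0$. If $(n_j)$ is not parallel to $(\sigma_j)$, we integrate by parts as before. On the boundary $t_1=t_2$, the weight is absorbed by $K(k_1\tau_1)$. If $n_j=n\sigma_j$, then $k_1=2k_2$, and the weight is again absorbed by $K$. Hence $\|\BB[h_1,V_1]\|_X\les g^4$, and \eqref{CubicEst} follows.

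\medskip\noindent\emph{Step 5: the bound in $X^s$.}
Taking $w=e^{ikx}$ in \eqref{CubicEst} gives $\|\cS_\nu\|_{X^{-C}}\les g^3$ for some absolute $C$. On the other hand, $r=h-h_1$ solves \eqref{req} with $\tilde\psi=\psi^\sharp$ and $S=\{h_1,V\}$, so that $G\les g^2$. We have
\[
\cS_\nu=\OO(r-r^0)+\OO Pr^0+\OO P_0r^0-\bL_\nu\psi^\sharp .
\]
On a compact set of free orbits, $\|\nabla P_0\chi\|_{L^\infty}\les\|\chi\|_{L^1(\T)}$. Hence $\|\OO P_0r^0(t)\|_{H^2}\les g^2|t|^{-5/2}$. Proposition \ref{Transport} now gives $\|\cS_\nu\|_{X^{s'}}\les g^2$, and we conclude by interpolation.
\end{proof}

\section{The amplitude equation}

For $\tau,\sigma>0$, let $X_1=\log(1+\tau)$, $X_2=\log(1+\tau+\sigma)$ and $X_3=\log(1+2\tau+\sigma)$. The substitution $e^{-X_1}=x$, $e^{-X_2}=xy$ gives
\begin{align}
\mathsf K(a_1,a_2,a_3)&:=\iint\tau^2e^{-a_1X_1-a_2X_2-a_3X_3}\,d\sigma\,d\tau\notag\\
&=\int_0^1\!\!\int_0^1(1-x)^2\,x^{a_1+a_2+a_3-5}\,y^{a_2+a_3-2}\,(1+y-xy)^{-a_3}\,dx\,dy .\label{K}
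\end{align}
Taylor expansion at $x=0$ and $y=0$ shows that $\mathsf K/\big(\Gamma(a_1+a_2+a_3-4)\Gamma(a_2+a_3-1)\big)$ is entire. For $0<\Re\alpha<4$ and $\alpha'=4-\alpha$, define
\begin{gather*}
C(\alpha)=\mathsf K(\alpha,\alpha,\alpha'),\qquad \mathsf Q_\alpha(z)=\mathsf K(\alpha,\alpha,\alpha'+z),\\
\mathsf P_\alpha(z)=C(\alpha)-\mathsf K(\alpha+z,\alpha,\alpha')-\mathsf K(\alpha,\alpha+z,\alpha'),\qquad\Delta(z,\alpha)=\mathsf P_\alpha\mathsf P_{\alpha'}-\mathsf Q_\alpha\mathsf Q_{\alpha'} .
\end{gather*}
If $\Re\alpha=2$, then $\NN[|t|^{-\alpha}]=C(\alpha)|t|^{-\alpha}$, and $\Delta/|C|^2$ is the Mellin determinant of the linearized equation.

\begin{proposition}\label{Hyp}
For every $b\in\C\setminus\{0\}$ there is $\alpha$ with $\Re\alpha=2$ such that $\Re(bC(\alpha))>0$, and such that the only zero of $\Delta(\cdot,\alpha)$ on $i\R$ is a simple zero at the origin.
\end{proposition}

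\begin{proof}
\emph{Step 1: two zeros.}
Since $\mathsf P_\alpha(0)=-\mathsf Q_\alpha(0)$, we have $\Delta(0,\alpha)=0$. The trilinear operator in \eqref{N} maps $(|t|^{-\alpha},|t|^{-\alpha},|t|^{-\alpha'})$ to $C(\alpha)|t|^{-\alpha}$. Differentiating this identity in $t$ gives $\alpha\mathsf P_\alpha(1)=\alpha'\mathsf Q_\alpha(1)$. Exchanging $\alpha$ and $\alpha'$ and multiplying, we get $\Delta(1,\alpha)=0$.

\medskip\noindent\emph{Step 2: small real $\alpha>0$.}
We claim that $0$ and $1$ are then the only zeros in $\{\Re z\ge0\}$, and that they are simple. By \eqref{K}, $\alpha C(\alpha)\to\int_0^1y^2(1+y)^{-4}dy=1/24$ as $\alpha\to0$. The function $\alpha(\alpha+z)\Delta(z,\alpha)$ extends holomorphically to $\alpha$ near $0$ and $\Re z>-1/2$. At $\alpha=0$ the remaining integrals are Beta functions, and its value is
\[
\frac z{24}\,\mathsf P_4(z)=\frac z{24\cdot180}\Big(1-\frac{120}{(z+3)(z+4)(z+5)}\Big)=\frac{z(z-1)(z^2+13z+60)}{4320\,(z+3)(z+4)(z+5)} .
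\]
Hurwitz's theorem and Step 1 give the claim for bounded $z$.

For $\Re z\ge0$ and $|z|\ge1$, subtracting the value at $x=0$ in \eqref{K} shows that $\mathsf P_\alpha=C(\alpha)+O(1)$. We also have $|\mathsf Q_\alpha|\le C(\alpha)$. By the Riemann--Lebesgue lemma, $\mathsf P_{\alpha'}\to C(\alpha')$ and $\mathsf Q_{\alpha'}\to0$ as $|z|\to\infty$, uniformly for small $\alpha$. So there are no large zeros.

\medskip\noindent\emph{Step 3: continuation in $\alpha$.}
The set $\mathcal V=\{0<\Re\alpha<4:C(\alpha)C(\alpha')\ne0\}$ is connected. The function
\[
\widetilde\Delta(z,\alpha)=\frac{\Delta(z,\alpha)}{\Gamma(z+\alpha)\Gamma(z+\alpha')\Gamma(z+3)^2}
\]
is holomorphic on $\C\times\mathcal V$, and it has the same zeros as $\Delta$ when $\Re z\ge0$. Consider the analytic set
\[
\mathcal Z=\big\{(z,\alpha)\in\C\times\mathcal V:\ \widetilde\Delta(z,\alpha)=\widetilde\Delta(-z,\alpha)=0\big\}.
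\]
As $|z|\to\infty$ with $\Re z\ge0$, we have $\Delta\to C(\alpha)C(\alpha')$, locally uniformly in $\alpha$. Since one of $\pm z$ lies in this half-plane, the projection $\mathcal Z\to\mathcal V$ is proper and has finite fibers.

By Remmert's theorem, the image of an analytic set under a proper holomorphic map is analytic \cite{Chi}. Hence each irreducible component of $\mathcal Z$ is either a point or a curve that projects onto $\mathcal V$. By Step 2, such a curve has uncountably many points on one of the lines $z=0$, $z=1$, $z=-1$. It is therefore contained in that line. So $\mathcal Z$ has only countably many points off these lines.

If $\Re\alpha=2$, then $\overline{\Delta(z,\alpha)}=\Delta(\overline z,\alpha)$, so every imaginary zero gives a point of $\mathcal Z$. In addition, $\pr_z\Delta(0,\cdot)$ is holomorphic and, by Step 2, not identically zero. The condition on the zeros thus holds for all but countably many $\alpha\in2+i\R$.

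\medskip\noindent\emph{Step 4: the sign.}
We have $C(2-i\beta)=\int e^{i\beta X}dm(X)$, where $m$ is the image of a finite positive measure under $X=X_1+X_2-X_3$. In the variables of \eqref{K}, $1-e^{-X}=(1-x)(1-xy)\ge(1-x)^2$. So $m$ lives on $(0,\infty)$, and $m((0,\epsilon])\les\epsilon^{3/2}$. Hence
\[
\int_\R\frac{C(2-i\beta)}{1+\epsilon^2\beta^2}\,d\beta=\frac\pi\epsilon\int e^{-X/\epsilon}dm(X)\to0\qquad(\epsilon\to0).
\]
Suppose that $\Re(bC)\le0$ on the whole line. Monotone convergence then gives $\Re(bC)\equiv0$. This is impossible, because $\Re(bC)$ is the Fourier transform of a measure equal to $bm/2$ on $(0,\infty)$. So $\Re(bC)>0$ on an interval, and Step 3 concludes the proof.
\end{proof}

Fix such an $\alpha$, and use the time $y=\log|t|\ge y_0:=\log T_0$. The norm of $|t|^{-\alpha}\xi(y)$ in $X$ is equivalent to $\|\xi\|_{ul}=\sup_{y\ge y_0}\|\xi\|_{L^2(y,y+1)}$. We attach to $\xi$ the phase $\vartheta(y)=\int_{y_0}^y\Im\xi$, and define the real-linear operators
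\begin{gather*}
\Lambda\xi(y)=\frac1{C(\alpha)}\iint\Big(\xi(y+X_1)+\xi(y+X_2)+\overline{\xi(y+X_3)}\Big)\tau^2e^{-\alpha X_1-\alpha X_2-\overline\alpha X_3}\,d\sigma\,d\tau,\\
\mathcal T\xi=(1-\Lambda)(\xi+i\vartheta).
\end{gather*}

\begin{lemma}\label{Inv}
The operator $\mathcal T$ has a right inverse that is bounded for $\|\cdot\|_{ul}$. Moreover, let $A_0=|t|^{-\alpha}e^{i\vartheta}$. If $\|\xi\|_{ul}+\|\xi_1\|_{ul}\les\rho\le1$, then
\begin{equation}\label{Lin}
\frac{\NN[A_0(1+\xi_1)]}{C(\alpha)A_0}=1+\xi-\mathcal T\xi+\Lambda(\xi_1-\xi)+O_{ul}(\rho^2).
\end{equation}
\end{lemma}

\begin{proof}
Since $\Lambda i=i$, the term $(1-\Lambda)(i\vartheta)$ involves only the differences $\vartheta(y+X_j)-\vartheta(y)$. So $\mathcal T$ acts on $(\Re\xi,\Im\xi)$ as the identity plus a convolution with an $L^1$ kernel. On $e^{-zy}$, its symbol has determinant $(1-1/z)\Delta(z,\alpha)/|C(\alpha)|^2$, which does not vanish on $i\R$. By Wiener's lemma, the inverse of $\mathcal T$ on $\R$ has the same form. Since $\mathcal T\xi(y)$ depends only on $\xi|_{[y,\infty)}$, we obtain a right inverse by extending by zero, inverting and restricting.

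For \eqref{Lin}, we expand the product in \eqref{N} to first order. We have $|\vartheta(y+X_j)-\vartheta(y)|\les\rho(1+X_3)$, and $(1+X_3)^3\les e^{X_3/4}=|t_3/t|^{1/4}$. The remainder is then controlled by the weighted form of \eqref{Tri}.
\end{proof}

\section{Proof of Theorem \ref{Threshold}}

\noindent\emph{Step 1: choice of parameters.}
Take $\alpha$ from Proposition \ref{Hyp} with $b=b_*$. Let $\mu_1$ be a strictly linearly stable flat wave close to $\mu_*$, and let $\mu\in\BGK$ be close to $\mu_1$. Let $\nu$ be the flat profile obtained by composing the energy distributions of $\mu_1$ with the Hamiltonian of $\mu$. By continuity, Lemma \ref{Pole} applies to $\nu$ with $\gamma_0>0$. Define $g>0$, $\lambda$ and $\Omega\in\R$ by
\[
\lambda=b_*C(\alpha)g^2,\qquad p_0=-i\Omega-\lambda .
\]
This is possible because $\Re(b_*C(\alpha))>0$.

We first fix a small $\rho$. We then take $\mu_1$ close to $\mu_*$, so that $g$ is small. Next we take $\mu$ so close to $\mu_1$ that $[\mu-\nu]\le g^3$. Finally we take $T_0$ large. We write $o(1)$ for quantities that these choices make arbitrarily small.

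We have $\tM=1-\bL_\nu-\bL_{\mu-\nu}$, and $(1-\bL_\nu)^{-1}=O(g^{-2})$ by \eqref{PoleDec}. So \eqref{T2} gives {\bf(S)}.

Since $\phi_x=\DD v$, on an orbit with $n\omega=\Omega_*$ we have $(V_{u_*})_n=\psi^*_n$ and $(W_{w_*})_{-n}=\chi^*_{-n}$. Thus, for $u$ and $w$ as in \eqref{PoleDec}, the coefficient \eqref{b2} is $b_*+o(1)$.

\medskip\noindent\emph{Step 2: the unknowns.}
Let $\mathcal K$ be the set of pairs $(\xi,\psi^\sharp)$, with $\psi^\sharp$ real, such that $\|\xi\|_{ul}\le\rho$ and $\|\psi^\sharp\|_{X^s}\le\rho^2g^2$. It is convex. It is also compact and metrizable for weak convergence in $L^2_{loc}\times L^2_{loc}H^s$. For such a pair, set
\[
A=g\lambda(\pr_t+\lambda)^{-1}\big[A_0(1+\xi)\big]=:gA_0(1+\xi_1),\qquad\psi=2\Re\big(Ae^{-i\Omega t}u\big)+\psi^\sharp .
\]
The operator $\lambda(\pr_t+\lambda)^{-1}$ is bounded on $X$ uniformly in $g$, and $\|\dot A_0\|_X\les1/T_0$. Hence $\|A\|_X\les g$, $\|\dot A\|_X\les g^3$ and $\|\xi_1\|_{ul}\les\rho$. Moreover,
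\[
\xi_1-\xi=\lambda^{-1}e^{-y}(\pr_y-\alpha+i\vartheta')(1+\xi_1).
\]
Its integral against any translate of a fixed $C^1_c$ function is $O(1/|\lambda T_0|)$. Approximating the kernel of $\Lambda$ in $L^1$, we get $\|\Lambda(\xi_1-\xi)\|_{ul}=o(1)$.

To have a Lipschitz force, let $\psi_j$ be $\psi$ with $\psi^\sharp$ truncated to spatial frequencies at most $j$. Let $h_j$ solve \eqref{Mod} for $\psi_j$, with $h_j(-\infty)=0$. Integration along characteristics gives
\begin{equation}\label{Sup}
|h_j(t)|\le C_n|t|^{-1}\langle v\rangle^{-n}.
\end{equation}
Put $\cS=\OO h_j-\bL_\nu\psi_j$. The function $h_j$ is linear in $\mu=\nu+(\mu-\nu)$. By Proposition \ref{Transport}, the part $\mu-\nu$ contributes $O(g^4)$ to $\cS$ in $X^s$. Proposition \ref{Cubic} then gives $\|\cS\|_{X^s}\les g^{2+\theta}$ and
\[
(\cS,w)=e^{-i\Omega t}\big(b_*\NN[A]+\mathfrak r\big)+b'e^{i\Omega t}\overline{\NN[A]},\qquad\|\mathfrak r\|_X\les(\rho^2+o(1))g^3,
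\]
uniformly in $j$.

\medskip\noindent\emph{Step 3: the fixed point.}
By \eqref{PoleDec}, the equation $(1-\bL_\nu)\psi=\cS$ holds provided that
\begin{gather}
(\pr_t+\lambda)A=b_*\NN[A]+\mathfrak r,\label{F1}\\
\psi^\sharp=\mathbf R\cS+2\Re\Big(b'u\,(\pr_t-p_0)^{-1}\big[e^{i\Omega t}\overline{\NN[A]}\big]\Big).\label{F2}
\end{gather}
Divide \eqref{F1} by $g\lambda A_0$ and use \eqref{Lin}. The equation becomes $\mathcal T\xi=\mathfrak f(\xi,\psi^\sharp)$, where $\|\mathfrak f\|_{ul}\les\rho^2+o(1)$.

In \eqref{F2} we integrate by parts in time. Since $|i\Omega-p_0|\simeq1$ and $\|\pr_t\NN[A]\|_X\les g^5$, the last term is $O(g^3)$. So the right side of \eqref{F2} is $o(g^2)$ in $X^s$.

Consider the map that sends $(\xi,\psi^\sharp)$ to the pair formed by $\mathcal T^{-1}\mathfrak f$ and the right side of \eqref{F2}. It preserves $\mathcal K$. It is also continuous. Indeed, along a weakly convergent sequence, $\vartheta$, $A$ and the characteristics converge locally uniformly, and the remote past is controlled by the uniform bounds above. The Schauder--Tychonoff theorem gives a fixed point for each $j$.

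Let $j\to\infty$ along a subsequence. The fixed points converge in $\mathcal K$, and $\psi_j$ converges weakly to the potential $\psi$ of the limit. By \eqref{Mod} and \eqref{Sup}, the velocity averages of $h_j$ are compact in $C_{loc}H^{1-s}_x$. Since $\pr_x\psi_j$ converges weakly in $L^2_{loc}H^{s-1}_x$, we can pass to the limit in \eqref{Mod}. The limit satisfies \eqref{Sup} and $\psi=\OO h$. In particular $\psi\in L^\infty_tW^{2,\infty}$. So $\mu+h$ is transported by a Lipschitz flow, and it is continuous and nonnegative.

\medskip\noindent\emph{Step 4: instability.}
Set $x_0(t)=\int_{-\infty}^t\ell(\psi)=O(1/|t|)$. By Lemma \ref{Frame}(ii), $f=(\mu+h)(t,x+x_0,v)$ solves \eqref{VP}. It extends to all times and satisfies \eqref{Ancient}. In $X^s$ we have $\psi=2g\Re(A_0e^{-i\Omega t}u)+O(\rho g)$. The first term has norm $\simeq g$ because $A_0$ varies slowly. Hence $\psi\not\equiv0$.

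Suppose that $f(-T_0)\in\mathcal W$. By uniqueness, $f$ is a traveling wave, and \eqref{Ancient} forces $f\equiv\mu$. Then $\psi=\phi(\cdot-x_0)-\phi$, so that $\dot x_0=-x_0+O(x_0^2)$. Since $x_0(-\infty)=0$, we get $x_0\equiv0$ and $\psi\equiv0$. This is a contradiction.

The set $\mathcal W$ is closed in $L^1$. Indeed, along a convergent sequence the fields converge uniformly. Either a subsequence of the speeds converges, or the limit is homogeneous. So $2\eps_0:=\operatorname{dist}_{L^1}(f(-T_0),\mathcal W)$ is positive. Fine enough mollifications of $f(-T_0-j)$, with $t_j=j$, give the smooth solutions in {\bf(I)}. This proves Theorem \ref{Threshold}.\qed

\begin{proof}[Optimality in Theorem \ref{Time}]
We apply \eqref{T1} to $h$, noting that $P_0h^0=0$. This gives $\|\mathsf m_Th(-T)\|_{L^2}\les T^{-3/2}$ and $\|\OO P_0h(-T)\|_{H^{s'}}\les T^{-2}$. The proof of \eqref{T1} bounds the density and the momentum of $P_0h$ separately, and $\langle h,v\rangle=0$. Hence $h(-T)$ satisfies \eqref{Data} with $\delta=CT^{-3/2}$. The corresponding solution reaches a translate of $f(-T_0)$ in time $T-T_0\les\delta^{-2/3}$.
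\end{proof}

\appendix
\section{Examples: proof of Proposition \ref{Example}}\label{App}

We use a small Langmuir wave. The Langmuir mode that travels in the opposite direction is driven by a resonance with $n=2$. We add a faint tail that damps it through $n=1$.

\subsection{The homogeneous profile}
For a profile $\mu_0\in C_c^\infty(\R)$, let $Z(z)=\int\mu_0'(v)(v-z)^{-1}dv$ for $\Im z\ge0$, with boundary values taken from above. Then $\M(p)e^{ikx}=(1-k^{-2}Z(ip/k))e^{ikx}$ for $k\ge1$. Negative $k$ follow by conjugation.

Suppose that $\mu_0\ge0$ has a single, nondegenerate, critical point $v_0$ in the interior of its support. We have
\[
(z-v_0)Z(z)=\int\frac{(v-v_0)\mu_0'(v)}{v-z}\,dv .
\]
Take imaginary parts, and note that $Z(v_0)<0$. It follows that $Z(z)>0$ only for real $z$ outside the interior of the support. There $Z=\int\mu_0(v-z)^{-2}dv$ is strictly monotone on each side.

Start from a symmetric $\mu_0$, scaled so that $Z=2$ at the ends of its support. Translate it so that the two roots of $Z=1$ are $0$ and $\Omega_0>0$. Now add a small multiple of a smooth function $q$, supported in the interior of $\operatorname{supp}\mu_0$, such that $q'(\Omega_0/2)>0$ and $\int qv^{-2}dv=\int q(v-\Omega_0)^{-2}dv=0$.

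The new profile is supported in $(0,\Omega_0)$ and has $\mu_0'(\Omega_0/2)>0$. The only zeros of its dielectric operator in $\{\Re p\ge0\}$ are $p=0$, once for each of $k=\pm1$, and $p=\mp i\Omega_0$ for $k=\pm1$. All four are simple.

\subsection{The waves}
Let $\chi_0\ge0$ be a smooth bump supported near $\Omega_0$, with $\chi_0'(\Omega_0)<0$. We look for waves of the form
\[
\mu=\kappa\Big[(\mu_0+\beta\chi_0)\big(\sqrt{v^2-2\phi}\big)\mathbf 1_{v>0}+\epsilon\,e^{\phi-v^2/2}\Big],\qquad\phi=\eps(2\cos x+\phi^\perp).
\]
Here $\phi^\perp$ is even and orthogonal to $1$ and $\cos x$, and we normalize $\phi$ by its mean. The density is a smooth function of $\phi$. For $\kappa=1$ and $\beta=\epsilon=0$, its derivative at $0$ is $-Z(0)=-1$.

Divide the mean-free part of the Poisson equation by $\eps$. The implicit function theorem then gives $(\kappa,\phi^\perp)$, smooth in $(\eps,\beta,\epsilon)$ and equal to $(1,0)$ at the origin. A rescaling of $t$ and $v$ sets the mean density to $1$. It does not affect the properties below, so we ignore it. For small $\eps>0$ and $\beta,\epsilon\ge0$, these waves belong to $\BGK$. They are flat when $\epsilon=0$. When $\epsilon>0$, they are positive and have nonzero slope at the separatrix. From now on $\epsilon=0$.

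\subsection{The threshold}
By Lemma \ref{Reg}, $\M$ is invertible on $\{\Re p\ge0\}$ away from $0$ and $\pm i\Omega_0$.

The frequencies on $\operatorname{supp}\nabla\mu$ are bounded below. So in a fixed disc about $0$, the operators $1-\M$ and $1-\tM$ are holomorphic and of trace class. By Rouch\'e's theorem, $\det\M$ has exactly two zeros in this disc. By \eqref{tM}, $\det\M=(p/(1+p))^2\det\tM$. Hence $\tM$ is invertible there.

Near $-i\Omega_0$, we reduce $\M$ to a scalar function $\mathfrak d(p;\eps,\beta)$ by a Schur complement on $e^{ix}$. Write $p=-i\Omega$. At $\eps=\beta=0$ we have
\[
\pr_\Omega\mathfrak d=-Z'(\Omega_0)\in\R\setminus\{0\},\qquad\Im\pr_\beta\mathfrak d=-\pi\chi_0'(\Omega_0)\ne0 .
\]
So there is a unique $C^1$ curve $(\Omega_\eps,\beta_\eps)$ of real solutions of $\mathfrak d=0$. It is even in $\eps$, by the translation $x\mapsto x+\pi$. Conditions (T1) and (T2) hold along it. The same transversality gives $\pr_\beta\gamma_0\ne0$. Hence the waves with $\beta$ on one side of $\beta_\eps$ are strictly linearly stable.

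\subsection{Nondegeneracy}
It remains to show that $\beta_\eps>0$ and $b_*\ne0$. To first order in $\eps$, the wave shifts spatial harmonics by $\pm1$. The neutral mode is therefore $\psi^*=e^{ix}+\eps c_2e^{2ix}+o(\eps)$, and $\chi^*$ is a nonzero multiple of $e^{-ix}$ up to $O(\eps)$.

Write the first two harmonics of the distribution of the mode as $h_1e^{ix}+\eps h_2e^{2ix}$. Since $\mu=\mu_0-\phi\mu_0'/v+o(\eps)$, the linearized equation gives
\[
h_1=-\frac{\mu_0'}{v-\Omega_0},\qquad(2v-\Omega_0)h_2=-2c_2\mu_0'+\pr_v\Big(\frac{\mu_0'}v+\frac{\mu_0'}{v-\Omega_0}\Big).
\]
Let $Z_2=Z(\Omega_0/2)$. We integrate by parts in the Poisson equation and use $Z(0)=Z(\Omega_0)=1$. This gives
\[
-4c_2=-c_2Z_2+\int\frac{\mu_0'\,dv}{v(v-\Omega_0)(v-\Omega_0/2-i0)}=-c_2Z_2+\frac{4(1-Z_2)}{\Omega_0^2}.
\]
On free orbits, $x=\varphi+2\eps I^{-2}\sin\varphi+O(\eps^2)$. So on the orbit where $2\omega=\Omega_\eps$,
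\[
\psi^*_2=\eps\Big(c_2+\frac4{\Omega_0^2}\Big)+o(\eps)=\eps\,\Xi+o(\eps),\qquad\Xi=\frac{12}{\Omega_0^2(4-Z_2)}\ne0 .
\]
We also have $\psi^*_1=1+o(1)$ and $\psi^*_n=o(\eps)$ for $n\ge3$. Plemelj's formula gives
\[
0=\Im\big(\M(-i\Omega_\eps)\psi^*,\overline{\psi^*}\big)=-2\pi^2\sum_{n\omega=\Omega_\eps}\frac{\mu'}{\omega'}|\psi_n^*|^2 .
\]
Therefore $\beta_\eps\chi_0'(\Omega_0)=-\eps^2\mu_0'(\Omega_0/2)|\Xi|^2+o(\eps^2)$. In particular $\beta_\eps$ is positive and $\beta_\eps\simeq\eps^2$. In \eqref{b}, the term $n=1$ thus has modulus $\simeq\eps^2$, while the other terms are $O(\eps^4)$. Hence $b_*\ne0$ for small $\eps>0$.\qed

\end{document}
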